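\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\w}{\mathfrak w}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathbb V}
\newcommand{\M}{\mathbb M}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\tom}{\widetilde\omega}
\newcommand{\kk}{\mathbf k}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Bun}{\operatorname{Bun}}

\begin{document}

\title[Kernel vertex algebras]{Kernel vertex algebras for quantum Langlands dualities: existence, positivity, and the polygon relation}
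\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frenkel and Gaiotto attach to a chain of junctions in 4d gauge theory a direct sum of modules over affine algebras and $\W$-algebras. It is expected to be a vertex algebra and to yield the kernel of a quantum Langlands duality. For all simple Lie algebras, irrational levels and chains, we show that this sum is a simple vertex superalgebra, and we determine exactly when its conformal dimensions are positive. We then lift the defining relation of the duality group to these algebras. This extends the Urod decomposition from simply-laced types to all types. For $F_4$ and $G_2$ it presents the principal $\W$-algebra, tensored with the $E_8$ lattice algebra, as an extension of three and five principal $\W$-algebras respectively.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

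Let $G$ be a simple complex Lie group with lacing number $m$. Quantum geometric Langlands dualities relate categories of twisted $D$-modules on $\Bun_G$ and $\Bun_{{}^LG}$. They are indexed by words in two transformations of the twisting parameter,
\[
S:\ka\mapsto-1/m\ka,\qquad T:\ka\mapsto\ka+1 .
\]
These generate a Hecke group, with defining relations
\begin{equation}\label{hecke}
S^2=1,\qquad (ST^{-1})^N=1,\qquad N=3,4,6\ \text{ for }\ m=1,2,3 .
\end{equation}

Frenkel and Gaiotto \cite{FG}, building on \cite{CG}, proposed to obtain kernels of the dualities by localizing vertex algebras. A word in $S,T$ gives a chain of junctions between boundary conditions. The chain gives a sum of modules over two affine algebras and several $\W$-algebras. Their main example is a family $X_{p,q}(G)$ involving one $\W$-algebra, whose conformal dimensions they showed to be positive when $p,q\ge1$ and $pq>1$. The vertex algebra structure itself was predicted by gauge theory. They asked for a general positivity criterion, and left open the positivity of their candidate kernel of $S$ for $G_2$. They also expected different chains with the same ends to give the same $D$-modules.

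Several pieces of this picture have since been established. Moriwaki \cite{Mo} constructed the algebras with no $\W$-algebra factor in types $A,B,C$, and in all types for even shifts. The tensor category of the relevant $\W$-modules was described by Creutzig, Dhillon and Nakatsuka \cite{CDN} in simply-laced types and by Arakawa and Li \cite{AL} in general. A proof of the global equivalence at irrational level is announced in \cite{OAI}.

For $m=1$, the second relation in \eqref{hecke} is realized by the Urod decomposition of Bershtein--Feigin--Litvinov \cite{BFL} and Arakawa--Creutzig--Feigin \cite{ACF}. It rests on the simply-laced coset theorem \cite{ACL}. Related cosets exist in types $B,C$; see \cite{CL,CKL}. For $\mathfrak{sp}_{2r}$, a decomposition agreeing with ours appears without proof in an untypeset passage of the arXiv source of \cite{CDN}. We know of no earlier statement for $F_4$ or $G_2$.

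Our results hold for every simple Lie algebra and every irrational level.

\begin{enumerate}
\item \emph{Existence} (Theorem \ref{exist}). Every chain gives a simple vertex superalgebra. This includes all $X_{p,q}(G)$. The main input here is \cite{AL}.

\item \emph{Positivity} (Theorem \ref{pos}). We give a necessary and sufficient condition. The candidate of \cite{FG} for $G_2$ fails it, and so does every other chain representing the same duality.

\item \emph{The polygon relation} (Theorem \ref{polygon}). This is the main theorem, and its proof uses neither tensor categories nor coset theorems. It realizes $(ST^{-1})^N=1$ in all types. For $G_2$ it gives an embedding
\[
\W_{\frac{\ell}{3\ell+1}}\otimes\W_{\frac{3\ell+1}{6\ell+3}}\otimes\W_{\frac{2\ell+1}{3\ell+2}}\otimes\W_{\frac{3\ell+2}{3\ell+3}}\otimes\W_{\ell+1}\hookrightarrow\W_\ell\otimes V_{E_8},
\]
together with its branching rules. It follows that positive definite chains representing the same duality carry algebras which differ only by lattice factors (Corollary \ref{indep}).
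\end{enumerate}

We do not prove that the localizations of these algebras are kernels of equivalences.

Section \ref{chains} sets up chains, and Sections \ref{sec:exist} and \ref{sec:pos} treat existence and positivity. Section \ref{sec:polygon} proves the polygon relation, starting from $SL_2$. Section \ref{sec:moves} applies it to the kernels, and Section \ref{future} lists what remains open.

\section{Chains of junctions}\label{chains}

\subsection{Notation}
Levels are shifted by the critical value, and irrational means in $\C\setminus\mathbb Q$. Let $\g$ be simple of rank $r$. Note that $\sqrt m=2\cos(\pi/N)$. We place the roots of $\g$ in a Euclidean space with complexification $\h$, scaled so that long roots have square length $2\sqrt m$. The vectors $2\al/(\al,\al)$ are then the roots of ${}^L\g$, with the same scaling.

Put $\g_j=\g$ for even $j$ and $\g_j={}^L\g$ for odd $j$. Let $Q_j\subset P_j$, $\al_{i,j}$ and $\rho_j$ be the root and weight lattices, simple roots and Weyl vector of $\g_j$. We write $w\cdot\la=w(\la+\rho_j)-\rho_j$. On $P_j\times P_{j+1}$ the inner product is the canonical pairing. The form $\sqrt m(\,,)$ is even on $Q_j$, and
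\begin{equation}\label{incl}
\sqrt m\,Q_j\subset Q_{j+1},\qquad \sqrt m\,P_j\subset P_{j+1}.
\end{equation}

A \emph{chain} consists of integers $\kk=(k_1,\dots,k_n)$ and irrational numbers $\ka_0,\dots,\ka_n$ with $\ka_{j-1}+1/m\ka_j=k_j$. Equivalently,
\begin{equation}\label{chain}
t_{j-1}^{-1}+t_j=\sqrt m\,k_j,\qquad\text{where } t_e=1/(\sqrt m\,\ka_e).
\end{equation}
We picture a path with nodes $0,\dots,n+1$, in which the edge $e$ joins the nodes $e$ and $e+1$. The nodes $1,\dots,n$ are \emph{inner}. In gauge theory, nodes are boundary conditions and edges are junctions.

\subsection{The $\W$-algebra of an edge}
The edge $e$ carries $\W_e=\W_{\ka_e}(\g_e)\simeq\W_{1/m\ka_e}(\g_{e+1})$, with conformal vector $\om_e$. The Miura map embeds it in the Heisenberg vertex algebra of $\h$. For $\la\in P_e$ and $\mu\in P_{e+1}$, let $\pi^e_{\la,\mu}$ be the Fock module of momentum
\[
p_e(\la,\mu)=t_e^{1/2}\la-t_e^{-1/2}\mu .
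\]
By irrationality, the momentum determines $(\la,\mu)$. The lowest conformal dimension is
\begin{equation}\label{dim}
\begin{split}
h_e(\la,\mu)={}&\frac{t_e}2(\la,\la+2\rho_e)+\frac1{2t_e}(\mu,\mu+2\rho_{e+1})\\
&-(\la+\rho_e,\mu+\rho_{e+1})+(\rho_e,\rho_{e+1}).
\end{split}
\end{equation}
The highest weight vectors of $\pi^e_{-\al_{i,e},0}$ and $\pi^e_{0,-\al_{i,e+1}}$ have dimension $1$. We call them the left and right \emph{screening vectors}. We use two facts from \cite{AF}.

\begin{itemize}
\item[(W1)] $\W_e$ is the joint kernel of the zero modes of the left screening vectors, and also of the right ones.
\item[(W2)] For dominant $\la,\mu$, the twisted Drinfeld--Sokolov reduction $M^e_{\la,\mu}$ of a Weyl module is simple. It is the submodule of $\pi^e_{\la,\mu}$ generated by the highest weight vector. It has a resolution whose $q$th term is $\bigoplus_{l(w)=q}\pi^e_{w\cdot\la,\mu}$.
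\end{itemize}

This module is written $M_{(\la,\mu),\ka_e}$ in \cite{FG} and $T_{\la,\mu}$ in \cite{AF,AL}.

\begin{lemma}\label{link}
If $M^e_{\la,\mu}$ is a subquotient of $\pi^e_{\la',\mu'}$, then $(\la',\mu')=(w\cdot\la,w\cdot\mu)$ for some $w$ in the Weyl group.
\end{lemma}

\begin{proof}
A Fock module has the same composition factors as the Verma module with the same highest weight. Indeed, traces of products of modes on graded pieces are polynomial in the momentum, and the two modules are isomorphic for generic momentum.

By \cite{Ar}, this Verma module is the image of an affine Verma module under an exact functor, which takes each simple module to the corresponding simple module or to zero. At irrational level the integral Weyl group is the finite one, acting on $\la'$. So by \cite{KK} each composition factor has the highest weight of some $\pi^e_{w'\cdot\la',\mu'}$.

The highest weight of $\pi^e_{\la,\mu}$ determines the Weyl orbit of $p_e(\la+\rho_e,\mu+\rho_{e+1})$. Hence $\la'=w_1\cdot\la$ and $\mu'=w_2\cdot\mu$. If $w_1\ne w_2$, then \eqref{dim} gives $h_e(\la',\mu')-h_e(\la,\mu)>0$, which is impossible.
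\end{proof}

\subsection{Junction algebras}
Let $n\ge1$. Define a symmetric form on $\bigoplus_{j=1}^nP_j$ by
\[
B(\la,\la)=\sqrt m\sum_{j=1}^nk_j(\la_j,\la_j)-2\sum_{j=1}^{n-1}(\la_j,\la_{j+1}).
\]
The lattice $L=\bigoplus_{j=1}^nQ_j$ is even, and pairs integrally with $\bigoplus P_j$. Choose a lattice $L\subset\Gamma\subset\bigoplus P_j$ on which $B$ is integral, and let $\Gamma^+$ be its set of dominant elements. Writing $\V$ for Weyl modules, put
\begin{equation}\label{X}
X_\kk(\Gamma)=\bigoplus_{\la\in\Gamma^+}\V_{\la_1,1/m\ka_0}\otimes M^1_{\la_1,\la_2}\otimes\dots\otimes M^{n-1}_{\la_{n-1},\la_n}\otimes\V_{\la_n,\ka_n}.
\end{equation}
If the first affine level is $-\ka$, then the second is $g_\kk(\ka)$, where
\[
g_\kk=ST^{-k_n}S\cdots ST^{-k_1}S .
\]
A \emph{junction algebra} is a structure of simple vertex superalgebra on \eqref{X} which is a conformal extension of the term $\la=0$.

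Take $\g_1=\operatorname{Lie}G$ and $\kk=(q,p)$, and let $\Gamma$ be the sum of the character and cocharacter lattices of $G$. Then \eqref{X} is $X_{p,q}(G)$, and the integrality of $\Gamma$ is the condition on $p,q$ in \cite{FG}. The dual weights used there are absorbed by the diagram automorphism $-w_0$.

\section{Existence of the kernel vertex algebras}\label{sec:exist}

For an abelian group $A$ with a quadratic form $\chi:A\to\C^\times$, let $\mathrm{Vec}_A^\chi$ be the braided category of $A$-graded spaces with self-braidings $\chi$. It exists and is unique up to equivalence \cite{JS}.

We first shift levels in the Kazhdan--Lusztig category. The next lemma is Conjecture A of \cite{Mo}. It is proved there for even $k$ and in types $A,B,C$, and in \cite{CDN} for simply-laced types; see also \cite{AL}.

\begin{lemma}\label{shift}
Let $1/m\ell'=1/m\ell+k$, with $\ell$ irrational and $k\in\Z$. Put $\chi(\la)=e^{\pi i\sqrt m\,k(\la,\la)}$. Then $\V_{\la,\ell'}\mapsto\V_{\la,\ell}\boxtimes\C_{\la+Q}$ extends to a fully faithful braided functor $\KL_{\ell'}\to\KL_\ell\boxtimes\mathrm{Vec}^\chi_{P/Q}$.
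\end{lemma}

\begin{proof}
Let $\mathcal V_\ell$ be the category of finite-dimensional $P$-graded spaces with braiding $e^{\pi i(\la,\mu)/\sqrt m\ell}$. By \cite{KL}, $\KL_\ell$ is the braided category of finite-dimensional weight modules over the quantum group.

The quantum group is the double of its positive part, which is the Nichols algebra $\mathfrak B_\ell$ of $\bigoplus_i\C_{\al_i}\in\mathcal V_\ell$. Thus $\KL_\ell$ is the braided category of Yetter--Drinfeld modules over $\mathfrak B_\ell$ in $\mathcal V_\ell$ \cite{Ma}.

Comparing quadratic forms, $\mathcal V_{\ell'}$ is equivalent to the subcategory of $\mathcal V_\ell\boxtimes\mathrm{Vec}^\chi_{P/Q}$ spanned by the objects $\C_\la\boxtimes\C_{\la+Q}$. This equivalence takes $\mathfrak B_{\ell'}$ to $\mathfrak B_\ell\boxtimes\mathbf 1$. Passing to Yetter--Drinfeld modules proves the lemma.
\end{proof}

We use the following results of \cite[Theorems 2--4 and Corollary 5]{AL}. Finite sums of the $M^e_{\la,\mu}$ form a semisimple rigid vertex tensor category $\mathcal T_e$. Drinfeld--Sokolov reduction gives braided equivalences of $\KL_{\ka_e}(\g_e)$ and $\KL_{1/m\ka_e}(\g_{e+1})$ with the subcategories spanned by the $M^e_{\la,0}$ and the $M^e_{0,\mu}$. Finally, $M^e_{\la,0}\boxtimes M^e_{0,\mu}\simeq M^e_{\la,\mu}$, with double braiding $e^{-2\pi i(\la,\mu)}$.

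\begin{theorem}\label{exist}
For every chain and every $\Gamma$ there is a junction algebra on $X_\kk(\Gamma)$, in which the term $\la$ has parity $B(\la,\la)$.
\end{theorem}

\begin{proof}
We follow the gluing method of \cite{CKM2,Mo}. Consider the categories
\[
\mathcal E=\KL_{1/m\ka_0}(\g_1)\boxtimes\mathcal T_1\boxtimes\dots\boxtimes\mathcal T_{n-1}\boxtimes\KL_{\ka_n}(\g_n),\qquad \mathcal P=\mathrm{Vec}^{\chi}_{\oplus P_j/Q_j},
\]
where $\chi(\la)=e^{-\pi iB(\la,\la)}$. We allow infinite direct sums. Each inner node $j$ gives a braided subcategory $\KL_{1/m\ka_{j-1}}(\g_j)\boxtimes\KL_{\ka_j}(\g_j)$ of $\mathcal E$. Let $E_{j,\la}$ be its simple object with both highest weights equal to $\la$.

The chiral differential operators on the simply-connected group \cite{AG}, with one action twisted by $-w_0$, form a commutative algebra $\bigoplus_\la\V_{\la,-\ka_j}\boxtimes\V_{\la,\ka_j}$. Its part of dimension zero is the ring of functions on the group. So the product of the terms $\la$ and $\la^*=-w_0\la$ has a non-zero vacuum component. By \eqref{chain} and Lemma \ref{shift}, this algebra gives a commutative algebra
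\[
\mathcal O_j=\bigoplus_\la E_{j,\la}\boxtimes\C_{\la+Q_j}\quad\text{in }\mathcal E\boxtimes\mathcal P .
\]

The double braiding between terms of $\mathcal O_j$ and $\mathcal O_{j+1}$ is $e^{-2\pi i(\la,\mu)}$ in $\mathcal E$ and $e^{2\pi i(\la,\mu)}$ in $\mathcal P$. For non-adjacent nodes both are trivial. Hence $\mathcal O_1\otimes\dots\otimes\mathcal O_n$ is commutative.

Take its subalgebra of degrees in $\Gamma/L$. On this subgroup $\chi$ is the character $(-1)^{B(\la,\la)}$, so this part of $\mathcal P$ has a braided functor to super vector spaces. We obtain a commutative superalgebra in $\mathcal E$ with underlying object \eqref{X}. Such an algebra is the same as a vertex superalgebra extension \cite{HKL,CKM1,CMY}.

The terms of \eqref{X} are simple and pairwise non-isomorphic, so a non-zero ideal contains some term $\la$. We have $\la^*\in\Gamma^+$, since $\la+\la^*\in L$. The vacuum component of the product of these two terms is a tensor product of surjections onto the unit object. So the ideal contains the vacuum.
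\end{proof}

\section{Conformal dimensions}\label{sec:pos}

Call a chain \emph{positive} if all dimensions in \eqref{X} are non-negative and only multiples of the vacuum have dimension zero. Let $d_j\in\{0,1,2\}$ be the number of inner nodes adjacent to the inner node $j$.

\begin{theorem}\label{pos}
For any $\Gamma$, a chain is positive if and only if
\[
k_j\ge d_j\ \text{ for all }j,\qquad\text{and}\qquad\sqrt m\,k_j>d_j\ \text{ for some }j .
\]
In this case $B$ is positive definite and the graded pieces are finite-dimensional.
\end{theorem}

\begin{proof}
By \eqref{chain} and \eqref{dim}, the term $\la$ has lowest dimension $\Delta(\la)=\frac12B(\la,\la)+B(\la,\rho)$. Here
\begin{align*}
B(\la,\la)&=\sum_{j<n}|\la_j-\la_{j+1}|^2+\sum_j(\sqrt m\,k_j-d_j)|\la_j|^2,\\
B(\la,\rho)&=\sum_j(\la_j,\sqrt m\,k_j\rho_j-d_j\rho_{j+1}).
\end{align*}
The vector $\sqrt m\rho_j-\rho_{j+1}$ is dominant, since its product with $\al_{i,j}$ is $0$ or $m-1$. So the stated conditions make $B$ positive definite and give $B(\la,\rho)\ge0$ for dominant $\la$. This proves sufficiency and finiteness.

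Conversely, let $\vartheta_j$ be the dominant short root of $\g_j$ (the highest root if $m=1$), and let $h$ be the Coxeter number. Placing $\vartheta_j$ at the node $j$ and $0$ elsewhere gives
\begin{equation}\label{theta}
\Delta=k_jh-d_j\hgt\vartheta_j .
\end{equation}
The pair $(h,\hgt\vartheta_j)$ equals $(h,h-1)$, $(2r,r)$, $(2r,2r-2)$, $(12,8)$, $(6,3)$ in types $ADE$, $B_r$, $C_r$, $F_4$, $G_2$. Thus $2\hgt\vartheta_j\ge h$. If $k_j<d_j$, then $k_j\le d_j/2$, and so $\Delta\le0$.

In the remaining case, $k_j=d_j$ for all $j$, and $m=1$ or $n=1$. Placing $\vartheta_j$ at every node then gives $\Delta=0$.
\end{proof}

For example, $X_{p,q}(G)$ is positive exactly when $p,q\ge1$ and $mpq>1$.

Since $T$ acts on $D$-modules by tensoring with a line bundle, any chain with $g_\kk=T^aST^b$ is a candidate kernel of $S$. For $m=1$ and $m=2$, the chains $(1)$ and $(1,1)$ are positive candidates. For $G_2$, the quadruple extension proposed in \cite[\S10.4]{FG} is the chain $(1,1,1,1)$.

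\begin{cor}
For $G_2$, the chain $(1,1,1,1)$ contains a field of dimension $-1$. No chain with $g_\kk=T^aST^b$ is positive.
\end{cor}

\begin{proof}
By \eqref{theta}, $\Delta(0,\vartheta_2,\vartheta_3,0)=0+0-(\vartheta_2,\vartheta_3)=-1$.

In the coordinate $\sqrt m\,\ka$, the lower left entry of $g_\kk\in PSL_2(\mathbb R)$ is $\pm D_n$, where $D_{-1}=0$, $D_0=1$ and $D_j=\sqrt m\,k_jD_{j-1}-D_{j-2}$. For $T^aST^b$ this entry is $\pm1$. For a positive chain with $m=3$, induction gives $D_j/D_{j-1}\ge\sqrt3$ for $1\le j<n$. Then $D_n/D_{n-1}\ge\sqrt3-1/\sqrt3>1$, so $D_n>1$.
\end{proof}

\section{The polygon relation}\label{sec:polygon}

\subsection{Free fields}
Fix a chain with $B$ positive definite, allowing $n=0$. We now place $\W$-algebras on the two outer edges as well, and put $\mathbb W=\W_0\otimes\dots\otimes\W_n$. A \emph{label} is an element $\la\in\bigoplus_{j=0}^{n+1}P_j$. We view $L$ as a set of labels with $\la_0=\la_{n+1}=0$. Put
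\[
p(\la)=\big(p_e(\la_e,\la_{e+1})\big)_e\in\h^{n+1},\qquad \Pi_\la=\bigotimes_{e=0}^n\pi^e_{\la_e,\la_{e+1}},\qquad F(\la)=\bigoplus_{\mu\in\la+L}\Pi_\mu .
\]
Let $e^\la$ be the highest weight vector of $\Pi_\la$. For dominant $\la$ it generates the simple $\mathbb W$-module $\M_\la=\bigotimes_eM^e_{\la_e,\la_{e+1}}$.

By \eqref{chain}, $p$ embeds $(L,B)$ isometrically. So $F=F(0)$ is the tensor product of the Heisenberg algebra of $L^\perp$ and the lattice vertex algebra $V_L$. Each $F(\la)$ is an $F$-module. It is graded by dimension with respect to $\sum\om_e$, with finite-dimensional pieces. A vector $\xi\in F(\la)$ defines, by skew-symmetry, a derivation $\xi_{(0)}:F\to F(\la)$.

We write $\mu\le\la$ if $\la-\mu$ is a sum of simple roots at inner nodes. This defines subspaces $F_{\le\la}$ and $F_{<\la}$ of $F(\la)$. Put $\beta_i=(-\al_{i,0},0,\dots,0)$.

\subsection{The statement}
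The \emph{polygon chain} of irrational level $\ell$ has $n=N-2$, all $k_j=1$, and $\ka_n=\ell+1$. Its data are as follows.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{|c|c|c|}\hline
\g&L&\ka_0,\dots,\ka_n\\\hline
A,D,E&Q&\frac{\ell}{\ell+1},\ \ell+1\\\hline
B_r,C_r&D_{2r}&\frac{\ell}{2\ell+1},\ \frac{2\ell+1}{2\ell+2},\ \ell+1\\\hline
F_4&E_8&\frac{\ell}{2\ell+1},\ \frac{2\ell+1}{2\ell+2},\ \ell+1\\\hline
G_2&E_8&\frac{\ell}{3\ell+1},\ \frac{3\ell+1}{6\ell+3},\ \frac{2\ell+1}{3\ell+2},\ \frac{3\ell+2}{3\ell+3},\ \ell+1\\\hline
\end{array}
\]
Put $t=1/(\sqrt m\,\ell)$, so that $t_0=t+\sqrt m$ and $t_n^{-1}=t^{-1}+\sqrt m$. The symbols $\pi_{\la,\mu}$ and $M_{\la,\mu}$ without a superscript refer to $\W_\ell(\g)$.

\begin{lemma}\label{split}
The lattice $L$ is as in the table, and $L^*=\bigoplus_{j=1}^nP_j$. There is an isometry $L^\perp\simeq\h$ under which
\[
p(\la)=(t^{1/2}\la_0-t^{-1/2}\la_{n+1})+\delta(\la),\qquad\delta(\la)\in L^* .
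\]
If all $\la_j$ lie in $Q_j$, then $\delta(\la)\in L$.
\end{lemma}

\begin{proof}
Put $[j]=\sin(j\pi/N)/\sin(\pi/N)$. The form $B$ is the tensor product of $(\,,)$ with a tridiagonal matrix whose leading minors are $[2],\dots,[N-1]=1$. So $L$ is positive definite, of determinant $\prod\det Q_j$. For $F_4$ and $G_2$, consecutive $Q_j$ are dual to each other. Thus $L$ is even unimodular of rank $8$. In types $B,C$ the form is $|x|^2+|x-y|^2$ with $x\in\Z^r$ and $y\in D_r$, which gives $D_{2r}$. Comparing indices gives $L^*$.

The projection of $p(\la)$ to $L^\perp$ is $p(\bar\la)$, where $\bar\la$ has the outer components of $\la$ and satisfies $\bar\la_{j-1}+\bar\la_{j+1}=\sqrt m\,\bar\la_j$. The solution is $\bar\la_j=[j+1]\la_0+[j]\la_{n+1}$. Therefore
\[
|p(\bar\la)|^2=(\la_0,t_0\la_0-\bar\la_1)+(\la_{n+1},t_n^{-1}\la_{n+1}-\bar\la_n)=|t^{1/2}\la_0-t^{-1/2}\la_{n+1}|^2 ,
\]
which gives the isometry. The claims about $\delta(\la)=p(\la-\bar\la)$ follow from \eqref{incl}.
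\end{proof}

Hence $F(\la)=\pi_{\la_0,\la_{n+1}}\otimes V_{L+\delta(\la)}$. Apply the lemma to the label $\rho=(\rho_j)$ and put $\varrho=-\delta(\rho)$. We see that $\sum\om_e$ is the conformal vector of $\W_\ell(\g)$ plus a shifted conformal vector of $V_L$. For the latter, the exponential of momentum $a$ has dimension
\begin{equation}\label{latdim}
\tfrac12(a,a)-(a,\varrho).
\end{equation}

\begin{theorem}\label{polygon}
For every simple $\g$ and irrational $\ell$ there is an embedding $\mathbb W\hookrightarrow\W_\ell(\g)\otimes V_L$ with the following property. For every label $\la$ with $\la_0,\la_{n+1}$ dominant, there is an isomorphism of graded $\mathbb W$-modules
\begin{equation}\label{branch}
M_{\la_0,\la_{n+1}}\otimes V_{L+\delta(\la)}\simeq\bigoplus_{\mu\in(\la+L)^+}M^0_{\la_0,\mu_1}\otimes M^1_{\mu_1,\mu_2}\otimes\dots\otimes M^n_{\mu_n,\la_{n+1}} .
\end{equation}
\end{theorem}

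In particular, the conformal vector of $\mathbb W$ induces the grading \eqref{latdim}, so the extension is conformal.

To prove the theorem, we deform the vectors $\om_e$ inside $F$ by terms of lower label, and construct screening vectors $\xi_i$ commuting with them. We then bound the joint kernel of the $\xi_{i(0)}$ from both sides.

\subsection{The case of $SL_2$}
Let $\g=\mathfrak{sl}_2$, with simple root $\al$. A \emph{blow-up} replaces an edge of level $\ell$, possibly an outer one, by the polygon chain of level $\ell$. It inserts a node with $k=1$ and raises $k$ by one at the adjacent inner nodes.

A single step of the next proof is a free field form of the Urod construction \cite{BFL,ACF}. Deforming by a product of two screening currents is also familiar from \cite{FS}.

\begin{lemma}\label{rankone}
Suppose that a chain is obtained from a chain with $n=0$ by blow-ups. Then there are $\tom_e\in F$ and $\xi\in F(\beta)$ such that:
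\begin{enumerate}
\item[(a)] the $\tom_e$ are commuting Virasoro vectors with the central charges of the $\om_e$, and $\xi_{(0)}\tom_e=0$;
\item[(b)] $\tom_e-\om_e$ is a combination of vectors $e^\la$ of dimension $2$ with $\la<0$, and $\xi$ is a combination of vectors $e^\la$ of dimension $1$ with $\la\le\beta$;
\item[(c)] $\xi$ has a non-zero term whose momentum is orthogonal to $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n=0$ take $\tom_0=\om_0$ and $\xi=e^\beta$. Now blow up the edge $j$, and let $\om',\om''$ belong to the two new edges. By Lemma \ref{split}, the new algebra is $F\otimes V_{\Z\gamma}$ with $(\gamma,\gamma)=2$. The vector $e^{x\gamma}$ has dimension $x^2-x$. The label of $e^\la\otimes e^{x\gamma}$ at the new node is $\la_j+\la_{j+1}+x\al$. Put $u=e^\gamma$ and $v=e^{-\gamma}$.

Let $\sigma$ be the left screening vector of the old edge $j$, with momentum $q$. Choose $\eta$ in the Heisenberg space of that edge with $(\eta,q)=1$. The derivation $(\eta\otimes u)_{(0)}$ preserves dimension and raises the $\gamma$-degree. Its exponential $\Phi$ is therefore an automorphism of the new algebra and its modules. Directly,
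\begin{equation}\label{Phi}
\Phi(e^\la\otimes1)=e^\la\otimes\big(1+(\eta,p(\la))u\big),\qquad\Phi(e^\la\otimes u)=e^\la\otimes u .
\end{equation}

\emph{The two new edges.} The vector $v$ commutes with itself and is primary of dimensions $(1,1)$ for $(\om',\om'')$. So, in $\la$-bracket notation with variable $z$,
\[
[\om'{}_zv]=[v_z\om'']=(L'_{-1}+z)v,\qquad[\om''{}_zv]=[v_z\om']=(L''_{-1}+z)v .
\]
It follows that $\om'+cv$ and $\om''-cv$ are commuting Virasoro vectors for every $c\in\C$.

We have $\Phi(\sigma)=\sigma+\sigma\otimes u$. The two terms have labels $(-\al,-\al,0)$ and $(-\al,0,0)$, hence dimensions $(0,1)$ and $(1,0)$. An exponential $y$ satisfies $y_{(0)}\om'=\partial L'_0y-L'_{-1}y$. Therefore
\[
\Phi(\sigma)_{(0)}(\om'+cv)=-L'_{-1}\sigma\pm c\,(q+\gamma)_{(-1)}\sigma .
\]
The vector $q+\gamma$ spans the Heisenberg space of the first new edge, so we can choose $c$ to make this zero. Then $\Phi(\sigma)_{(0)}$ also kills $\om''-cv$, because it kills $\om'+\om''$.

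By (W1), $\Phi^{-1}(\om'+cv)$ and $\Phi^{-1}(\om''-cv)$ lie in $\W_j\otimes V_{\Z\gamma}$. As they have dimension $2$, they have the form $\om_j\otimes a'+1\otimes b'$ and $\om_j\otimes a''+1\otimes b''$, with $a',a''\in\C+\C u$.

\emph{The new data.} Since $\W_j$ is a universal Virasoro algebra, $\om_j\mapsto\tom_j$ defines a homomorphism $\W_j\to F$. Applying it to these two vectors, and then applying $\Phi$, gives
\[
\om'+cv+\Phi\big((\tom_j-\om_j)\otimes a'\big),\qquad\om''-cv+\Phi\big((\tom_j-\om_j)\otimes a''\big).
\]
Take these, together with $\Phi(\tom_e\otimes1)$ for $e\ne j$ and $\Phi(\xi\otimes1)$. Property (a) holds by construction, and (c) holds by \eqref{Phi}.

For (b), we only have to exclude terms $e^\la\otimes u$ with $\la_j=\la_{j+1}=0$. By \eqref{Phi}, $\Phi$ creates none. Let $y$ be the sum of the terms of $\tom_j-\om_j$ with $\la_j=\la_{j+1}=0$. It commutes with $\om_j$, so the corresponding part of $\tom_{j(1)}\tom_j=2\tom_j$ reads $y_{(1)}y=2y$. Since $y\in F_{<0}$, looking at a maximal label shows that $y=0$.
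\end{proof}

\subsection{Vanishing of obstructions}
We return to arbitrary $\g$. Let $\w$ be the Lie algebra spanned by the $L_k$, $k\ge-1$. We use cochains with finite support. The cochain $L^*_{k_1}\wedge\dots\wedge L^*_{k_q}\otimes y$ has $L_0$-weight equal to the dimension of $y$ plus $\sum k_a$, and $\sum k_a\ge-1$. By Cartan's homotopy formula, only weight zero contributes to cohomology. Also, $L_{-1}$ is injective on a Fock module of non-zero momentum. This gives:

\begin{itemize}
\item[(H1)] $H^0(\w,\pi^e_{\la,\mu})=0$ unless $\la=\mu=0$.
\item[(H2)] $H^\bullet(\w,\pi^e_{\la,\mu})=0$ unless $h_e(\la,\mu)\in\Z_{\le1}$.
\item[(H3)] If $h_e(\la,\mu)=1$, a $1$-cocycle is trivial as soon as its value on $L_{-1}$ has no component along the highest weight vector.
\end{itemize}

Call an edge \emph{active} for a label $\la$ if $(\la_e,\la_{e+1})\ne(0,0)$, and \emph{acyclic} if $h_e(\la_e,\la_{e+1})\notin\Z_{\le1}$. By the K\"unneth formula, for a set $I$ of edges,
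\begin{equation}\label{kun}
H^q(\w^I,\Pi_\la)=0\quad\text{if $I$ contains an acyclic edge or more than $q$ active edges.}
\end{equation}
Formula \eqref{dim} gives two kinds of acyclic edges.

\begin{itemize}
\item[(A1)] One end carries $0$ and the other carries $-b$, where $b$ is a sum of at least two simple roots. Then $h_e$ is irrational or equals $\hgt b$.
\item[(A2)] The ends carry $-\al_{i,e}$ and $-\al_{i',e+1}$ with $i\ne i'$. Then $h_e=2-(\al_{i,e},\al_{i',e+1})\ge2$.
\end{itemize}

Call $\la$ \emph{pure of index $i$} if every $\la_j$ is a multiple of $\al_{i,j}$, and \emph{mixed} if there is no such $i$. Let $A$ be the direct sum of $n+1$ centerless Virasoro Lie conformal algebras. It acts on $\Pi_\la$ through the $\om_e$.

\begin{lemma}\label{obstr}
Let $\la$ be mixed. If $\la\le0$, then $H^2(A,\Pi_\la)=0$. If $\la\le\beta_i$, then $H^1(A,\Pi_\la)=0$.
\end{lemma}

\begin{proof}
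By \cite{BKV}, $H^\bullet(A,\Pi_\la)$ is computed by the cokernel of an injective endomorphism $\partial$ of the cochain complex of $\w^{n+1}$. So it vanishes in degree $q$ if $H^\bullet(\w^{n+1},\Pi_\la)$ vanishes in degrees $q$ and $q+1$. We apply \eqref{kun}.

If $\la<0$ has at most three active edges, it is supported on one node or on two adjacent nodes. If $\la\le\beta_i$ has at most two active edges, it is supported in $\{0,1\}$. In either case, suppose that no edge is acyclic. By (A1), each non-zero $\la_j$ is minus a simple root. By (A2), $\la$ is then pure.
\end{proof}

\subsection{Arbitrary simple Lie algebras}
From now on the chain is the polygon chain. Let $\sigma_i$ be the left screening vectors of $\W_\ell(\g)$.

\begin{prop}\label{vir}
There are commuting Virasoro vectors $\tom_e\in\om_e+F_{<0}$ of dimension $2$, and vectors $\xi_i\in F_{\le\beta_i}$ of dimension $1$, such that $\xi_{i(0)}\tom_e=0$ and $\xi_i$ contains $\sigma_i\otimes1$ with coefficient $1$.
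\end{prop}

\begin{proof}
Fix $i$ and write $\al_{i,j}=c_j\al$ with $(\al,\al)=2$. Then $c_jc_{j+1}=1$. The pure labels of index $i$ in $L$ span a subalgebra of $F$. It is the tensor product of a Heisenberg algebra with the algebra $F$ of an $\mathfrak{sl}_2$ chain, and each $\om_e$ splits accordingly. That chain has the irrational parameters $c_e^2t_e$ and the integers $\sqrt m\,c_j^2$.

Up to reversal, these integers form the sequence $(1)$, $(1,2)$ or $(1,3,1,3)$. All three arise by blow-ups:
\[
\varnothing\to(1)\to(1,2)\to(2,1,3)\to(1,3,1,3).
\]
So Lemma \ref{rankone} applies. We take from it the components of $\tom_e-\om_e$ and of $\xi_i$ that are pure of index $i$. All components of the label in (c) are proportional to $\al$. Its momentum is therefore orthogonal to the whole of $L$, and after rescaling this term is $\sigma_i\otimes1$.

Do this for every $i$. A pure component of the required equations involves only pure components of the same index, so these equations hold.

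We choose the mixed components by descending induction on the height of $\la$. Suppose that the Virasoro and commutation relations hold in all labels above $\la$. By the Jacobi identity, their defect in the label $\la$ is a $2$-cocycle of $A$ with values in $\Pi_\la$. Changing the $\la$-components of the $\tom_e$ adds an arbitrary coboundary. By Lemma \ref{obstr} we can remove the defect, using vectors of dimension $2$ by homogeneity. The process ends because graded pieces are finite-dimensional.

In the same way, if $\xi_{i(0)}\tom_e$ vanishes above $\la$ for all $e$, its $\la$-components form a $1$-cocycle of $A$. We remove it by choosing the $\la$-component of $\xi_i$.
\end{proof}

Let $K\subset F$ be the joint kernel of the derivations $\xi_{i(0)}$. It is a vertex subalgebra.

\begin{prop}\label{lift}
The Miura map $\mathbb W\to\Pi_0$ lifts to a graded homomorphism $\mathbb W\to K\cap F_{\le0}$.
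\end{prop}

\begin{proof}
Fix $e$ and let $I$ be the set of the other edges. Let $Z_e$ be the commutant in $F_{\le0}$ of the $\tom_{e'}$, $e'\in I$. It is the space of invariants for the deformed action of $\w^I$. The component of an invariant at a maximal label is invariant for the undeformed action. Every $\la<0$ has an active edge in $I$, so the homomorphism $Z_e\to F_{\le0}/F_{<0}=\Pi_0$ is injective.

We lift $x\in\W_e$ to $Z_e$ label by label. The obstruction at $\la$ lies in $H^1(\w^I,\Pi_\la)$. By \eqref{kun} and (A1), this group vanishes unless $\la$ is minus a simple root, placed at an end of $e$. In that case let $e'$ be the other edge at this node. The $\la$-component of $\tom_{e'}$ is a multiple of $e^\la=\sigma\otimes\sigma'$, where $\sigma,\sigma'$ are screening vectors of $e,e'$. So the value of the obstruction on $L^{e'}_{-1}$ is a multiple of $(\sigma\otimes\sigma')_{(0)}x$. Its component along $\sigma'$ is $\sigma_{(0)}x=0$. By (H3) and the K\"unneth formula, the obstruction vanishes.

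We obtain homomorphisms $\W_e\to Z_e$, $x\mapsto\tilde x$, taking $\om_e$ to $\tom_e$. If $y$ commutes with $\tom_e$, then $\tom_{e(0)}(\tilde x_{(k)}y)=-k\,\tilde x_{(k-1)}y$. Descending induction on $k$ shows that $y$ commutes with $\tilde x$. So the images of the different $\W_e$ commute.

Finally, $\xi_{i(0)}\tilde x\in F_{\le\beta_i}$ is $\w^I$-invariant. If it is non-zero, a maximal label in its support has no active edge in $I$. This forces $e=0$ and the label $\beta_i$. But the component there is a screening operator of $\W_0$ applied to $x$, which is zero.
\end{proof}

Each $F(\la)$ is now a $\mathbb W$-module. The $F_{\le\mu}$ are submodules, and $F_{\le\mu}/F_{<\mu}=\Pi_\mu$ carries the usual action. For a label $\la$, let $\la^w$ be obtained by replacing $\la_0$ with $w\cdot\la_0$.

\begin{lemma}\label{count}
Let $\la_0,\la_{n+1}$ be dominant, and let $Y$ be the kernel of a graded $\mathbb W$-homomorphism $F(\la)\to\bigoplus_iF(\la^{s_i})$. Then, coefficient by coefficient,
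\[
\ch Y\ \ge\sum_{\mu\in(\la+L)^+}\ch\M_\mu=\ch\big(M_{\la_0,\la_{n+1}}\otimes V_{L+\delta(\la)}\big).
\]
If equality holds, then $Y\simeq\bigoplus_\mu\M_\mu$.
\end{lemma}

\begin{proof}
By (W2) and Lemma \ref{split}, the right side is $\sum_w(-1)^{l(w)}\ch F(\la^w)$. By \eqref{dim}, $h_e(w\cdot\nu,w\cdot\nu')=h_e(\nu,\nu')$. So $\sum_w(-1)^{l(w)}\ch\pi^0_{w\cdot\la_0,\mu_1}$ is anti-invariant in $\mu_1$, and it equals $\ch M^0_{\la_0,\mu_1}$ for dominant $\mu_1$. Restricting the sum over $\mu_1$ to dominant weights produces an alternating sum on the next edge. Repeating this along the chain proves the identity.

Suppose that $\M_\mu$ is a subquotient of $\Pi_\nu$, with $\nu_{n+1}=\mu_{n+1}$. Applying Lemma \ref{link} to the edges from right to left gives $\nu=\mu$. Hence $\M_\mu$ does not occur in any $F(\la^{s_i})$. It does occur in $F_{\le\mu}$, so it occurs in $Y\cap F_{\le\mu}$. The $\M_\mu$ are pairwise non-isomorphic, and the inequality follows.

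If equality holds, the other composition factors of $Y\cap F_{\le\mu}$ are modules $\M_\nu$ with $\nu<\mu$ dominant. Let $j$ be the first node with $\nu_j\ne\mu_j$. Then $|\nu_j+\rho_j|<|\mu_j+\rho_j|$, so the two values of $h_{j-1}$ differ by an irrational number. Decomposing $Y\cap F_{\le\mu}$ by the generalized eigenvalues of the $\tom_{e(1)}$ modulo $\Z$ therefore splits off $\M_\mu$ as a submodule. By the equality of characters, these submodules span $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polygon}]
Call the eigenvalue of $\varrho_{(0)}$ the \emph{charge}. The vector $\xi_i\in\pi_{-\al_{i,0},0}\otimes V_L$ has dimension $1$. By \eqref{latdim}, any of its components with lattice momentum $a\ne0$ satisfies $(a,\varrho)\ge\frac12(a,a)>0$. Thus
\[
\xi_i=\sigma_i\otimes1+(\text{terms of positive charge}).
\]
Let $K_0$ be the span of the lowest charge components of homogeneous elements of $K$. Then $\ch K_0=\ch K$, and $K_0\subset\W_\ell(\g)\otimes V_L$ by (W1). Lemma \ref{count}, applied to the map $(\xi_{i(0)})_i$, gives the opposite inequality of characters. Hence $K_0=\W_\ell(\g)\otimes V_L$.

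In particular, $K$ contains a vector $\tilde\varrho$ of dimension $1$ equal to $\varrho$ plus terms of positive charge. On each graded piece of each $F(\la)$, the operator $\tilde\varrho_{(0)}-\varrho_{(0)}$ strictly raises charge. So every $y$ of charge $c$ is the lowest component of a unique eigenvector $\Theta y$ of $\tilde\varrho_{(0)}$, whose eigenvalue is $c$.

Since $\tilde\varrho_{(0)}$ is a derivation, uniqueness gives $\Theta(x_{(k)}y)=(\Theta x)_{(k)}\Theta y$. Thus $\Theta$ is an automorphism of $F$, compatible with the modules $F(\la)$. As $\tilde\varrho_{(0)}$ preserves $K$, we have $K=\Theta(K_0)$. The required embedding is the map of Proposition \ref{lift} followed by $\Theta^{-1}$.

By (W2), $M_{\la_0,\la_{n+1}}\otimes V_{L+\delta(\la)}$ is the kernel of a $K_0$-homomorphism $F(\la)\to\bigoplus_iF(\la^{s_i})$. Conjugating by $\Theta$ gives a $K$-homomorphism, hence a $\mathbb W$-homomorphism. Its kernel attains equality in Lemma \ref{count}, which proves \eqref{branch}.
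\end{proof}

\section{Consistency of the junction calculus}\label{sec:moves}

A \emph{polygon move} replaces an edge $e$, $1\le e\le n-1$, by the polygon chain for $\g_e$ of level $\ka_e$:
\[
(\dots,k_e,k_{e+1},\dots)\ \longmapsto\ (\dots,k_e+1,\underbrace{1,\dots,1}_{N-2},k_{e+1}+1,\dots).
\]
By \eqref{hecke} it preserves $g_\kk$. Let $L^\circ$ be the lattice in the table. Fix an integral lattice $\Lambda$ between $L^\circ$ and its dual.

\begin{theorem}\label{move}
Let $X$ be a junction algebra for $(\kk,\Gamma)$, and let $\kk'$ be obtained by a polygon move. Then $X\otimes V_\Lambda$ is a junction algebra for $(\kk',\Gamma')$, with $\Gamma'\simeq\Gamma\oplus\Lambda$.
\end{theorem}

\begin{proof}
Send a weight of the new chain to the pair formed by its old components and $\delta$. By Lemma \ref{split}, this is an isometry onto $(\bigoplus P_j)\oplus(L^\circ)^*$. The preimage $\Gamma'$ of $\Gamma\oplus\Lambda$ is integral and contains the new root lattice. Applying \eqref{branch} to each term of $X\otimes V_\Lambda$ gives $X_{\kk'}(\Gamma')$. A tensor product of simple vertex superalgebras of countable dimension is simple.
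\end{proof}

\begin{lemma}\label{normal}
Fix $\g_1$ and $\ka_0$. All chains with $B$ positive definite and with the same $g_\kk$ are obtained from a single minimal chain by polygon moves.
\end{lemma}

\begin{proof}
Positive definiteness gives $k_j\ge1$. It also forbids $N-1$ consecutive ones, whose minor is $[N]=0$. A run of $N-2$ ones avoiding the positions $1$ and $n$ can be removed by an inverse move. This preserves positive definiteness, by Lemma \ref{split}. Remove such runs until none is left.

With $U=ST^{-1}$, the element $g_\kk S$ is the product of the words $U(SU)^{k_j-1}$. A maximal run of $l\ge0$ ones produces $U^{l+2}$ if it avoids both ends, and then $l\le N-3$. Otherwise it produces $U^{l+1}$ or $U^l$, with $l\le N-2$. So the product is the reduced word for $g_\kk S$ in the free product $\Z/2*\Z/N$. This word determines $\kk$: cut it between any two adjacent letters $U$.
\end{proof}

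By Theorem \ref{pos}, a positive chain is minimal. So a duality has at most one positive chain, which can be read off from its reduced word.

\begin{cor}\label{indep}
Let $X$ be a junction algebra for the minimal chain in Lemma \ref{normal}. Then every chain in that lemma has a junction algebra of the form $X\otimes V_\Lambda^{\otimes a}$. In types $B,C,D,E_8,F_4,G_2$ we may take $\Lambda$ unimodular. All these algebras then have isomorphic twisted $D$-modules of coinvariants, on any smooth projective curve with a spin structure.
\end{cor}

\begin{proof}
The first claim follows from Theorem \ref{move}. For the second, take $\Lambda=\Z^{2r}$ in types $B_r,C_r$, $\Lambda=\Z^r$ in type $D_r$, and $\Lambda=E_8$ otherwise. Both affine algebras act only on $X$. Coinvariants are multiplicative in tensor products \cite{BD}, and they are one-dimensional for free fermions and for $V_{E_8}$.
\end{proof}

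For these algebras, this is the independence of the junction expected in \cite{FG}.

\section{Remaining questions}\label{future}

\begin{itemize}
\item Is the localization of $X_\kk(\Gamma)$ a kernel of the duality $g_\kk$, as conjectured in \cite{FG}?
\item Is the junction algebra on \eqref{X} unique? Corollary \ref{indep} provides compatible choices, and we have not shown that there are no others.
\item Does Theorem \ref{polygon} hold with an affine algebra on an outer edge? This would be a coset theorem for $F_4$ and $G_2$.
\item For $G_2$, does $S$ have a positive kernel vertex algebra that is not of the form \eqref{X}?
\item What are the limits of these algebras at rational levels?
\end{itemize}

\end{document}
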